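\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newcommand{\bF}{\mathbb F}\newcommand{\bL}{\mathbb L}\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\fS}{\mathfrak S}\newcommand{\fq}{\mathfrak q}
\newcommand{\oK}{\overline K}\newcommand{\oV}{\overline V}\newcommand{\eps}{\varepsilon}
\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spf}{Spf}
\newtheorem{Th}{Theorem}
\newtheorem{pr}{Proposition}[section]
\newtheorem{thm}[pr]{Theorem}\newtheorem{lm}[pr]{Lemma}\newtheorem{cor}[pr]{Corollary}
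\theoremstyle{definition}\newtheorem{definition}[pr]{Definition}\newtheorem{example}[pr]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Torsion local systems are crystalline up to a twist]{Geometrically irreducible torsion local systems of small rank are crystalline up to a twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective scheme over $W(k)$ and let $K$ be an extension of $W(k)[1/p]$ of ramification index $e$. Consider a local system of rank $n$ on $X_K$ with coefficients in $\bF_q$, $\bZ/p^m$, $\bZ_p$, or any complete noetherian local ring with finite residue field of characteristic $p$. We show that if its reduction is geometrically absolutely irreducible and $en<p-1$, then a twist of it comes from a Fontaine-Laffaille module on $X$. In particular, the underlying geometric local system descends to the unramified base field. As an application, we find a gap in the possible ramification indices at $p$ of fields of moduli of Galois covers, including three-point covers, whose groups are irreducible subgroups of $GL_n(\bF_q)$. The proof combines prismatic crystals with Langton's algorithm and the Higgs-de Rham flow.
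\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a perfect field of characteristic $p$, put $W=W(k)$ and $K_0=W[1/p]$, and let $X$ be a smooth projective $W$-scheme with geometrically connected fibers. Let $K$ be a totally ramified extension of $K_0$ of degree $e$. Petrov \cite{pet} proved that a geometrically irreducible $\overline{\bQ}_p$-local system on any smooth variety over $K$ has a de Rham twist. Thus the $p$-adic Hodge theoretic hypothesis of the relative Fontaine-Mazur conjecture \cite{lz} is essentially automatic.

Geometry imposes much more than the de Rham property. The cohomology in small degrees of a smooth proper family over $X$, even with torsion coefficients, has the form $T(M)$ for a Fontaine-Laffaille module $M$ \cite{fl}, \cite{fal}. Our main result says that in small rank this integral structure is automatic as well. Let $\Lambda$ be a complete noetherian local ring with finite residue field $\bF$ of characteristic $p$.

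\begin{Th}[Theorem \ref{main}]\label{intro main}
Let $\bL$ be a local system of free $\Lambda$-modules of rank $n$ on $X_K$ such that $\bL\otimes_\Lambda\bF$ is absolutely irreducible on $X_{\oK}$. If $en<p-1$, then there are a character $\chi:G_K\to\Lambda^\times$ and a Fontaine-Laffaille module $M$ on $X$, with coefficients in $\Lambda$ and weights in $[0,n-1]$, such that
$$\bL\otimes\chi\simeq T(M)|_{X_K}.$$
\end{Th}

No lift of $\bL$ to characteristic zero is assumed, and nothing is assumed about its stalks. When $\Lambda$ is the ring of integers of a $p$-adic field, the theorem upgrades ``de Rham'' in Petrov's theorem to ``crystalline''. For a fixed smooth projective variety over a number field and a fixed $n$, it applies at all places above all large $p$.

The local system $T(M)$ is defined over $K_0$, so Theorem \ref{intro main} also contains a descent statement. It can be viewed as a torsion analog of Simpson's description of variations of Hodge structure as fixed points \cite{sim}.

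\begin{Th}[Theorem \ref{gap}]\label{intro gap}
Suppose that $k$ is algebraically closed. Let $\rho:\pi_1(X_{\oK})\to GL_n(\Lambda)$ be a continuous representation with absolutely irreducible reduction. If the $G_{K_0}$-orbit of its isomorphism class has fewer than $(p-1)/n$ elements, then this orbit is a single point and $\rho$ comes from a Fontaine-Laffaille module.
\end{Th}

The inequality cannot be relaxed in general (Example \ref{sharp}). Here is a consequence that does not mention $p$-adic Hodge theory.

\begin{cor}[Corollary \ref{branched}]\label{intro belyi}
Let $\Lambda$ be finite, and let $\rho:\pi_1(\mathbb P^1_{\overline{\bQ}}\setminus\{0,1,\infty\})\to GL_n(\Lambda)$ have absolutely irreducible reduction and local monodromies of order prime to $p$. In the field of moduli of $\rho$, every prime above $p$ is either unramified or has ramification index at least $(p-1)/n$.
\end{cor}

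The behavior at $p$ of three-point covers has been studied through stable reduction by Raynaud \cite{ray} and Wewers \cite{wew} when the Sylow $p$-subgroups have order $p$, and by Obus \cite{obus} when they are cyclic. Corollary \ref{intro belyi} allows groups such as $SL_n(\bF_q)$ and $SL_n(\bZ/p^m)$, with a bound independent of $q$ and $m$. We also obtain a good reduction criterion for such groups (Corollary \ref{good}).

Let us compare Theorem \ref{intro main} with earlier results on crystallinity. Lan, Sheng and Zuo \cite{lsz} describe the representations that are assumed to be Fontaine-Laffaille in terms of periodic Higgs bundles. Theorem \ref{intro main} shows that, under its hypotheses, there are no others up to twist. Esnault and Groechenig \cite{eg} prove crystallinity for rigid local systems and large $p$. The criteria of Guo-Yang \cite{gy} and Diao-Yao \cite{dy} start from crystalline stalks. The monodromy theorems of Diao-Moon-Yao \cite{dmy} and Du \cite{du} make a de Rham local system semistable after a cover. None of these produces a crystalline structure on an arbitrary torsion local system. On the other hand, we need a projective base with good reduction, small rank and residual irreducibility, so Theorem \ref{intro main} does not subsume \cite{pet}. It also does not show that $\bL$ comes from geometry.

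We now sketch the proof for $\Lambda=\bF_p$. By Bhatt and Scholze \cite{bs2}, $\bL$ defines a Frobenius-equivariant crystal $\cM$ over $k((u))$. A $k[[u]]$-lattice $\cN\subset\cM$ has a special fiber $V(\cN)$, which is a sheaf with connection on $X_k$. Langton's algorithm \cite{lgt} produces a lattice with semistable special fiber, and irreducibility forces such lattices to form a bounded set up to scaling. Frobenius pullback multiplies distances between lattices by $p$. It may destroy semistability, but a modification of size at most $e(n-1)$ along a Griffiths transverse filtration restores it. Expansion then shows that the semistable lattice is unique up to scaling. It is therefore fixed by the modified Frobenius, and this is exactly a Fontaine-Laffaille structure on its special fiber. For general $\Lambda$, the same expansion removes the obstructions to lifting the lattice and the filtration.

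The modified Frobenius lifts the Higgs-de Rham flow of \cite{lsz} to lattices. Our Frobenius on $W[[u]]$ and the comparison in Section \ref{comparison} are modeled on the work of Wach \cite{wach} and Tsuji \cite{tsuji}. The boundedness argument adapts the construction $\cF(\bL)$ of \cite[Section 8]{pet}, where the result it serves is credited to Beilinson.

\section{Preliminaries on Fontaine-Laffaille modules and prismatic crystals}

Until the end of Section \ref{comparison} we assume $en<p-1$ and put $h=n-1$. We may assume that $X_k$ has positive dimension. Stability means slope stability for a fixed polarization, tested on subsheaves preserved by the connection or the Higgs field. Semistable sheaves are torsion free, and Chern classes are taken in $\bQ_\ell$-cohomology of $X_{\overline k}$.

Let $V$ be a coherent $\cO_X$-module killed by a power of $p$, with an integrable connection. A \emph{filtration} of $V$ will mean a chain of coherent subsheaves $V=\Fil^0\supset\dots\supset\Fil^{h+1}=0$ with $\nabla\Fil^i\subset\Fil^{i-1}\otimes\Omega^1$. Let $\widetilde V$ be generated by symbols $[x]_i$, linear in $x\in\Fil^i$, subject to $[x]_{i-1}=p[x]_i$. Here $\Fil^i=V$ for $i<0$. If the filtration is locally split, the pullbacks of $\widetilde V$ under local Frobenius lifts form a module with connection $F^*\widetilde V$. In coordinates $t_j$, two lifts $\varphi,\varphi'$ are compared by
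\begin{equation}\label{faltings gluing}
[x]_i\mapsto\sum_I[\nabla_Ix]_{i-|I|}\otimes\frac{z^I}{I!},\qquad z_j=\frac{\varphi'(t_j)-\varphi(t_j)}p.
\end{equation}
A \emph{Fontaine-Laffaille module} $M$ is such a $V$ with a horizontal isomorphism $F^*\widetilde V\simeq V$. We write $\varphi_i(x)$ for the image of $1\otimes[x]_i$. For infinite $\Lambda$, a module with coefficients in $\Lambda$ is a compatible system over the finite quotients of $\Lambda$.

\begin{thm}[{\cite[Theorems 2.3, 2.4, 2.6, 2.6*]{fal}}]\label{faltings}
There is an exact fully faithful contravariant functor $D$ from Fontaine-Laffaille modules to local systems on $X_{K_0}$, with image closed under subquotients. If $p^mM=0$, then over a small affine $\Spf R$ we have $D(M)=\Hom_{\Fil,\varphi_i}(V,A_{\cris}(\overline R)/p^m)$. This group has order $p^l$, where $l$ is the length of $V$ at the generic point of $X_k$.
\end{thm}

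We put $T(M)=\Hom(D(M),\bQ_p/\bZ_p)$. We will also use the following results in characteristic $p$.

\begin{thm}\label{charp}
(i) The inverse Cartier transform $C^{-1}$ is an exact fully faithful functor from coherent Higgs sheaves on $X_k$, nilpotent of level less than $p$, to sheaves with connection. It preserves semistability and acts as $F^*$ on Chern classes. Locally it is Frobenius pullback, and for $\gr V/p$ the gluing is \eqref{faltings gluing} modulo $p$.

(ii) Let $k=\overline k$. A semistable Higgs sheaf or sheaf with integrable connection on $X_k$, of rank at most $p$ and with vanishing Chern classes, is locally free. Its Jordan-H\"older factors are locally free with vanishing Chern classes.

(iii) Let $k=\overline k$. A semistable sheaf with integrable connection of rank $r$ has a Griffiths transverse filtration in degrees $[0,r-1]$, with $\gr^0\ne0$, whose associated graded Higgs sheaf is semistable.
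\end{thm}

\begin{proof}
For (i) see \cite{ov}, \cite{lsz0} and \cite{lsz}. Part (ii) is \cite[Theorems 2.1, 2.2]{la2}. Part (iii) is \cite[Theorem 5.5]{la1} or \cite[Theorem A.4]{lsz}, after deleting the zero graded pieces and reindexing.
\end{proof}

We call a filtration as in (iii) a \emph{Simpson filtration}.

Let $E(u)=au^e+\dots+p\in W[u]$ be the multiple of the minimal polynomial of a uniformizer of $K$ with constant term $p$. Equip $\fS=W[[u]]$ with the Frobenius lift
$$\varphi(u)=a^{-n}u^{p-en}E^n,\qquad\text{and put}\qquad\fq=uE^n.$$
Then $(\fS,(E))$ is a prism with $\fS/E=\cO_K$, and $\varphi(u)\equiv0$, $\varphi(E)\equiv p$ modulo $\fq$. Let $C$ be the completion of $\oK$. The perfectoid ring $\fS_{\mathrm{perf}}/E$ is a completed colimit of finite flat $\cO_K$-algebras, so it maps to $\cO_C$. We fix a resulting map of prisms $\fS\to A_{\inf}(\cO_C)$.

Cover the formal completion of $X$ by finitely many \emph{charts} $\Spf R_\alpha$ with invertible \'etale coordinates $t_j$ and Frobenius $t_j\mapsto t_j^p$. The rings $A_\alpha=R_\alpha[[u]]$ are objects of the prismatic site of $X_{\cO_K}$ over $\fS$. Their coproducts $A_{\alpha\beta}$ are flat over $A_\alpha$ and $A_\beta$, and their formation commutes with reduction modulo $u$ \cite[Proposition 3.13]{bs1}.

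A \emph{crystal} is a collection of finite $A_\alpha$-modules killed by a power of $p$, with gluing isomorphisms over the $A_{\alpha\beta}$ satisfying the cocycle condition. By flatness, crystals form an abelian category on which $\varphi^*$ is exact. Inverting $u$, or equivalently $E$, in the definition gives \emph{Laurent crystals}. A \emph{lattice} in a Laurent crystal $\cM$ is a crystal $\cN\subset\cM$ with $\cN[1/u]=\cM$.

By \cite[Corollaries 3.7, 3.8]{bs2}, $p$-power torsion local systems on the generic fiber of a bounded $p$-adic formal scheme are equivalent to torsion Laurent $F$-crystals on its absolute prismatic site, compatibly with pullback. Restricting to our site gives an exact functor $\bL\mapsto(\cM,\psi)$, where $\psi:\varphi^*\cM\simeq\cM$. The base change of $(\cM,\psi)$ to $A_{\inf}(\cO_C)$ corresponds under the same equivalence to $\bL|_{X_C}$. If $\Lambda$ is finite and $\bL$ is free of rank $n$, then $\cM_\alpha$ is projective of rank $n$ over $\Lambda\otimes_{\bZ_p}A_\alpha[1/u]$.

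\begin{lm}\label{special fiber}
For a crystal $\cN$, the modules $\varphi^*(\cN_\alpha/u)$ glue to a coherent sheaf $V(\cN)$ with quasi-nilpotent integrable connection. On crystals killed by $u$, the functor $V$ is an equivalence onto such sheaves killed by a power of $p$.
\end{lm}

\begin{proof}
Let $I_\Delta$ be the ideal of the diagonal in $P=R_\alpha\widehat\otimes_WR_\beta$. Then $A_{\alpha\beta}/u$ is the completed envelope $P\{I_\Delta/p\}$. Its pullback along $\varphi:P\to P$ is $P\{\varphi(I_\Delta)/p\}$, which is the completed divided power envelope $D_{\alpha\beta}$ by \cite[Corollary 2.39]{bs1}. The same holds for triple products. The lemma is therefore faithfully flat descent along the maps $\varphi:R_\alpha\to R_\alpha$.
\end{proof}

\section{Frobenius pullbacks and Hodge modifications}

Our choice of $\varphi(u)$ makes $\varphi^*\cN/\fq$ depend only on $V(\cN)$.

\begin{lm}\label{constant}
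Let $A$ be an object of the site that receives a map from a chart and in which $(p,u)$ is a regular sequence. Then $E$ generates a divided power ideal of $A/\fq$, and $\varphi^*\cN(A)/\fq$ is naturally the value of the crystalline crystal $V(\cN)$ on $A/\fq\to A/E$. In particular, the gluing of $\varphi^*\cN/\fq$ is
\begin{equation}\label{taylor}
x\mapsto\sum_I\nabla_I(x)\frac{(Ey)^I}{I!},\qquad y_j=\frac{t'_j-t_j}E\in A_{\alpha\beta},
\end{equation}
where $t_j,t_j'$ are the two images of a coordinate.
\end{lm}

\begin{proof}
The ring $A/\fq$ is $p$-torsion free, and in it $E^j=p^{j-n}E^n$ for $j\ge n$. This gives the divided powers. On a chart the identification holds because $\varphi(u)\in(\fq)$. To compare the gluings, we must show that $\varphi:A_{\alpha\beta}/u\to A_{\alpha\beta}/\fq$ equals the composite through $D_{\alpha\beta}$. The two maps agree on $P$. Their source is the completion of a subring of $P[1/p]$, and their target is $p$-complete and $p$-torsion free, so they are equal.
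\end{proof}

A \emph{lift} of a local section $x$ of $V(\cN)$ is an element $\tilde x\in\varphi^*\cN_\alpha$ reducing to $x\otimes1$ modulo $\fq$. For instance, every element $1\otimes z$ with $z\in\cN_\alpha$ is a lift of its image in $V(\cN)$.

\begin{lm}\label{horizontal}
Let $\cN_1,\cN_2$ be crystals with $p\cN_2=0$. Any morphism $\varphi^*\cN_1\to\varphi^*\cN_2/u^{e+1}$ reduces modulo $u$ to a horizontal map $\rho_0:V(\cN_1)\to V(\cN_2)$.
\end{lm}

\begin{proof}
Modulo $(p,u^{e+1})$, formula \eqref{taylor} reads $1+E\sum y_j\nabla_j$. So $\rho_0$ is globally defined and, by flatness, $\sum y_j\nabla_j(\rho_0)=0$ over $A_{\alpha\alpha}/(p,u)$. Give the square-zero extension $R_\alpha\oplus\Omega^1_{R_\alpha}$ its natural Frobenius lift. The maps $r\mapsto r$ and $r\mapsto r+p\,dr$ induce a map from $A_{\alpha\alpha}/u$ to this ring sending $y_j$ to $dt_j$. Hence $\nabla(\rho_0)=0$.
\end{proof}

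Let $\cN$ be a $u$-torsion free crystal with a filtration on $V=V(\cN)$. Its \emph{Hodge modification} $\Phi\cN\subset\varphi^*\cN[1/u]$ is the span of all $E^{-i}\tilde x$ with $x\in\Fil^i$. Thus $\varphi^*\cN\subset\Phi\cN\subset E^{-h}\varphi^*\cN$.

\begin{lm}\label{rees}
(i) $\Phi\cN$ is a crystal, and $[x]_i\mapsto E^{-i}\tilde x$ induces a horizontal map $C^{-1}(\gr V/p)\to V(\Phi\cN)/p$.

(ii) Let $\Lambda$ be finite. If $\cN$ is locally free over $\Lambda\otimes A_\alpha$ and $\gr V$ is locally free over $\Lambda\otimes\cO_X$, the same rule gives a horizontal isomorphism $F^*\widetilde V\simeq V(\Phi\cN)$.
\end{lm}

\begin{proof}
Since $E^{-h}\fq\in(u)$, the class of $E^{-i}\tilde x$ in $\Phi\cN/u$ does not depend on the lift. As $E\equiv p$ modulo $u$, we get a map $\widetilde V\to\Phi\cN/u$ on each chart.

By \eqref{taylor}, the gluing sends $E^{-i}\tilde x$, modulo $u\varphi^*\cN$, to a sum indexed by $I$. For $|I|\le i$ the term is $E^{|I|-i}\widetilde{\nabla_Ix}\,y^I/I!$, which lies in $\Phi\cN$ by transversality. For $|I|>i$ the term lies in $\varphi^*\cN$ and is congruent modulo $u$ to $(p^{|I|-i}/I!)\widetilde{\nabla_Ix}\,y^I$. So $\Phi\cN$ is a crystal. Frobenius takes $y_j\in A_{\alpha\beta}/u$ to $z_j$, and so turns this formula into \eqref{faltings gluing}. This proves (i).

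In (ii), choose a local basis $x_l$ of $V$ adapted to the filtration, with degrees $i_l$. Then the $[x_l]_{i_l}$ form a basis of $\widetilde V$, and the $E^{-i_l}\tilde x_l$ form a basis of $\Phi\cN$.
\end{proof}

\begin{definition}\label{model}
Let $\Lambda$ be finite, put $B=\Lambda\otimes_{\bZ_p}\fS[1/u]$, and let $(\cM,\psi)$ be attached to $\bL$. A \emph{model} of $\bL$ consists of a $\Lambda$-stable lattice $\cN\subset\cM$, a $\Lambda$-stable filtration of $V(\cN)$, and an element $c\in B^\times$, such that the hypotheses of Lemma \ref{rees}(ii) hold and $c\psi(\Phi\cN)=\cN$.
\end{definition}

A model makes $V=V(\cN)$ a Fontaine-Laffaille module, through $F^*\widetilde V\simeq V(\Phi\cN)\simeq V$.

\section{Geometrically irreducible mod $p$ local systems have stable reduction}

In this section $\Lambda=\bF$ and $\bL$ is as in Theorem \ref{intro main}. The decomposition $\bF\otimes k=\prod_\sigma k_\sigma$ into fields splits every $\bF$-linear crystal into \emph{components}. We write $\sigma'$ for the index with $\psi(\varphi^*\cM_\sigma)=\cM_{\sigma'}$.

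\begin{thm}\label{residual}
The local system $\bL$ has a model $(\cE,\Fil,c)$ such that, over $\overline k$, every component of $V(\cE)$ is stable and has $\gr^0\ne0$.
\end{thm}

\begin{lm}\label{existence}
There is an $\bF$-stable lattice $\cN\subset\cM$ with $V(\cN)$ torsion free.
\end{lm}

\begin{proof}
The colimit of the rings $\cO(U)\otimes_W\cO_K$ over nonempty formal affine opens $U$ is a henselian discrete valuation ring with the same uniformizer as $\cO_K$. Its wild inertia is a normal pro-$p$ subgroup of the Galois group, so it acts trivially on irreducible mod $p$ representations. A tame extension is contained in the compositum of an unramified one with an extension of $K$. Hence there is a finite \'etale cover $f:U'\to U$ of some $U$ on whose generic fiber $\bL$ is an iterated extension of local systems pulled back from a finite unramified extension of $K$.

Thus $f^*\cM$ is an iterated extension of trivial Laurent crystals. It has a lattice, since rescaling an adapted basis by powers of $u$ makes the unipotent gluing matrix integral. Intersecting inside $f_*f^*\cM$ and taking the $\bF$-span gives an $\bF$-stable lattice $\cN_U\subset\cM|_U$. Shrink $U$ so that $\cN_U/u$ is locally free.

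Let $\cN_\alpha$ be the kernel of the map from $\cM_\alpha$ to the value of $\cM/\cN_U$ on $\Spf R'=U\cap\Spf R_\alpha$. We have $(R_\alpha/p)((u))\cap(R'/p)[[u]]=(R_\alpha/p)[[u]]$, and $\cM_\alpha$ is a summand of a free module. So $\cN_\alpha$ is finitely generated. The target of the map is $u$-power torsion. It follows that $\cN_\alpha[1/u]=\cM_\alpha$, and that the base changes of the target to $A_{\alpha\beta}$ and to its completed localization over $U$ coincide. By flatness the kernels glue. Finally, $\cN/u$ embeds into $\cN_U/u$, so it is torsion free.
\end{proof}

For a Laurent crystal killed by $p$, the class of $V(\cN)$ in $K_0(X_k)$ is independent of the lattice $\cN$, as one sees by reducing to $u\cN\subset\cN'\subset\cN$. By \eqref{taylor}, $V(\varphi^*\cN)=F^*V(\cN)$. Since $F^*$ multiplies $\mathrm{ch}_i$ by $p^i$, the existence of $\psi$ shows that all components of $V(\cN)$, for $\cN\subset\cM$, have vanishing Chern classes. The same applies after extending $k$.

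\begin{lm}\label{langton}
There is an $\bF$-stable lattice $\cE\subset\cM$ with $V(\cE)$ semistable.
\end{lm}

\begin{proof}
We run Langton's algorithm, starting from the lattice $\cN_0$ of Lemma \ref{existence}. If $V(\cN_j)$ is not semistable, let $B_j$ be its maximal destabilizing subsheaf and $G_j$ the quotient. Using Lemma \ref{special fiber}, let $\cN_{j+1}\subset\cN_j$ be the preimage of $B_j$. It is $\bF$-stable, and there is an exact sequence
$$0\to G_j\to V(\cN_{j+1})\to B_j\to0.$$
Suppose that the process never stops. The slopes of the $B_j$ are positive and non-increasing, and they drop whenever $B_{j+1}\cap G_j\ne0$. So eventually $B_{j+1}\subset B_j$ and $G_j\subset G_{j+1}$, with constant ranks and degrees. The $G_j$ then lie in one reflexive hull, so they stabilize. After reindexing, all these inclusions are isomorphisms.

Now $\cN_j=\cN_{j+1}+u^j\cN_0$, and all $u$-adic graded pieces of $\varprojlim\cN_0/\cN_j$ correspond to $G_0$. Hence $\cS=\bigcap\cN_j$ is a subcrystal with $V(\cS)=B_0$. Applying $\psi\varphi^*$ repeatedly to $\cS[1/u]$ and intersecting with $\cN_0$ gives subsheaves of $V(\cN_0)$ of degree $p^j\deg B_0$ for all $j$. This is impossible.
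\end{proof}

Until the last paragraph of this section we extend scalars so that $k=\overline k$. Then each $\cM_\sigma$ has rank $n$.

Call a crystal killed by $(p,u)$ \emph{basic} if its image under $V$ is a stable vector bundle with vanishing Chern classes. A nonzero map between such bundles is injective and has nowhere vanishing determinant, so it is an isomorphism. Therefore the iterated extensions of basic crystals that are killed by $p$ form a category $\cA$ closed under kernels and cokernels, whose objects have finite length.

Call a crystal $\cN$ killed by $p$ \emph{admissible} if $\cN/u^j\in\cA$ for all $j$. Admissible crystals are closed under cokernels and, by the Artin-Rees lemma, under kernels. So Laurent crystals with an admissible lattice form an abelian category $\cA[1/u]$, again with objects of finite length. By Theorem \ref{charp}(ii), the $\cE_\sigma$ are admissible. By Theorem \ref{charp} and Lemma \ref{rees}, if $\cN$ is admissible and $u$-torsion free of rank at most $n$, then so is $\Phi\cN$ for any filtration with semistable associated graded.

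Fix a $W$-point $x$ of a chart with Teichm\"uller coordinates. The fiber functor $\cN\mapsto\cN_x$ to $k[[u]]$-modules commutes with $\varphi^*$. It is exact and faithful on admissible crystals, because objects of $\cA$ are vector bundles over each $R_\alpha/p$.

\begin{lm}\label{simple}
Each $\cM_\sigma$ is a simple object of $\cA[1/u]$, and $\End(\cM_\sigma)=k((u))$.
\end{lm}

\begin{proof}
The functor $\varphi^*$ takes a composition series of $\cM$ to a strictly increasing chain in $\cA[1/u]$. As $\varphi^*\cM\simeq\cM$, this is again a composition series. So the socle of $\cM$ is stable under $\psi$ and $\bF$. It defines a nonzero sub-local system of $\bL|_{X_C}$, and therefore $\cM$ is semisimple.

The algebra $H=\prod\End(\cM_\sigma)$ is a Frobenius-stable subspace of the \'etale $\varphi$-module $\End(\cM_x)$ over $k((u))$. Hence $H\otimes C^\flat$ has a Frobenius-invariant basis. The invariants embed in $\End_{\bF}(\bL|_{X_C})=\bF$. Thus $\dim H\le[\bF:\bF_p]$, which is the number of components.
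\end{proof}

Define the \emph{distance} $d(\cN,\cN')$ between two lattices as the least value of $i+j$ such that $u^i\cN\subset\cN'$ and $u^j\cN'\subset\cN$. For locally free lattices it is the difference between the largest and smallest elementary divisors at the generic point of $u=0$.

\begin{lm}\label{diameter}
Any two admissible lattices in $\cM_\sigma$ are at distance at most $1$.
\end{lm}

\begin{proof}
We first show that the distances are bounded. Fix an admissible lattice $\cN$ and a basis $b=(b_1,\dots,b_n)\in\cN_x^{\oplus n}$ of $\cN_x$. Let $\cF_j$ be the smallest subobject of $(\cN/u^j)^{\oplus n}$ in $\cA$ whose fiber contains $b$. By minimality, $\cF_{j+1}$ maps onto $\cF_j$. So $\cQ=\varprojlim(\cN/u^j)^{\oplus n}/\cF_j$ is an admissible quotient of $\cN^{\oplus n}$ in whose fiber $b$ vanishes. If $\cQ[1/u]\ne0$, Lemma \ref{simple} would give a linear relation between the $b_i$. Thus $u^t\cQ=0$ for some $t$.

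Scale another admissible lattice so that $\cN'\subset\cN$ and $\cN'\not\subset u\cN$. Then $\cN'_x$ contains a primitive vector $\sum c_ib_i$. The surjection $(c_i):\cN^{\oplus n}\to\cN/\cN'$ kills $b$, so it factors through $\cQ$. Hence $d(\cN,\cN')\le t$.

Let $r$ be the largest distance that occurs in any component, attained by $\cN,\cN'$. Then $d(\varphi^*\cN,\varphi^*\cN')=pr$. Modification along Simpson filtrations moves each of these lattices by at most $eh$, and produces admissible lattices in the next component. So $pr\le r+2eh<r+2(p-1)$, and $r\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{residual}]
Put $\cN=\cE_\sigma$ and suppose that $V(\cN)$ is not stable. Then there is an exact sequence $0\to V'\to V(\cN)\to V''\to0$ of semistable bundles with vanishing Chern classes, of ranks $n',n''>0$. Let $\cN'\subset\cN$ be the preimage of $V'$. It is admissible, and $V(\cN')$ has the subbundle $V''$ with quotient $V'$.

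Choose Simpson filtrations on $V'$ and $V''$. Filter $V(\cN)$ by placing $V''$ in degrees $[0,n''-1]$ and shifting $V'$ up by $n''$. Filter $V(\cN')$ by placing $V'$ in degrees $[0,n'-1]$ and shifting $V''$ up by $n'$. Both associated graded Higgs bundles are $\gr V'\oplus\gr V''$, so $\Phi\cN$ and $\Phi\cN'$ are admissible. Let $\nu,\nu'$ denote the orders of divisibility by $u$ in these two lattices, at the generic point.

Choose local sections $z'$ of $\cN'$ and $z''$ of $\cN$ such that $1\otimes z'$ and $1\otimes z''$ have nonzero images in $\gr^0V'$ and $\gr^0V''$. The bases in the proof of Lemma \ref{rees} show that
$$\nu(1\otimes z')=en'',\quad\nu'(1\otimes z')=0,\qquad\nu(1\otimes z'')=0,\quad\nu'(1\otimes uz'')=en'.$$
Since $1\otimes uz''=u^p(1\otimes z'')$, the function $\nu-\nu'$ takes the values $en''$ and $p-en'$. Thus $d(\Phi\cN,\Phi\cN')\ge p-en\ge2$, contradicting Lemma \ref{diameter}.

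So $V(\cE_\sigma)$ is stable. By Nakayama's lemma, every admissible lattice in $\cM_\sigma$ is then of the form $u^i\cE_\sigma$. For Simpson filtrations on the components we therefore have $c\psi(\Phi\cE)=\cE$, where $c$ is a tuple of powers of $u$.

Finally, these data are defined over the original field $k$. Indeed, $\cE$ is defined over $k$. In each component, $\Phi\cE$ is the smallest multiple of $\psi^{-1}\cE$ containing $\varphi^*\cE$. The subsheaf $\Fil^i$ is the image of $\varphi^*\cE\cap E^i\Phi\cE$ in $V(\cE)$.
\end{proof}

\section{Lifting the lattice and the Hodge filtration}

Let $\Lambda$ be finite and not a field, and let $J=(\eps)$ be a minimal nonzero ideal. Let $\bL$ be as in Theorem \ref{intro main}. We keep the model of $\bL\otimes\bF$ given by Theorem \ref{residual}, and put $\oV=V(\cE)$. Thus $J\cM=\eps\cE[1/u]$. The decomposition into components lifts to $\Lambda$-linear crystals.

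\begin{pr}\label{lifting}
Any model $(\cN',\Fil,c')$ of $\bL/J$ that lifts this residual model lifts to a model of $\bL$.
\end{pr}

Multiply $\psi$ by a lift of $c'$, and use the result to identify $\varphi^*\cM$ with $\cM$. Then $\Phi\cN'=\cN'$ and $\Phi\cE=\cE$. For a tuple $j=(j_\sigma)$ of nonnegative integers, an \emph{extension of index $j$} is a $\Lambda$-stable lattice $\cN\subset\cM$ with image $\cN'$ in $\cM/J$ and with $\cN\cap J\cM=u^{-j}\eps\cE$. We use the same term for a single component.

Extensions of large index exist. To construct one, lift local bases of $\cN'$ and add $u^{-j}\eps\cE$ to their span. The gluing matrices are integral modulo $J$, so they preserve the result for large $j$.

\begin{lm}\label{unique}
Two extensions of the same index differ by multiplication by an element of $1+JB$.
\end{lm}

\begin{proof}
Subtracting preimages in the two lattices of a section of $\cN'$ defines a $\Lambda$-linear morphism $\cN'\to J\cM/u^{-j}\eps\cE$. It factors through $\cE$. By stability, $\End_{\bF}(\oV,\nabla)=\bF\otimes k$. Induction on the order of the pole shows that the morphism is multiplication by some $\beta\in JB$. Then $1+\beta$ takes one lattice to the other.
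\end{proof}

\begin{lm}\label{flat}
There is an extension of index $0$.
\end{lm}

\begin{proof}
Choose $\cN$ with each $j_\sigma$ minimal. Let $j=j_\sigma$ be the largest of these numbers, and suppose $j>0$. Put $\cN_0=u^{-j}\eps\cE_\sigma$, and consider $\cP=\varphi^*\cN_\sigma\subset\cM_{\sigma'}$ and $\cP_0=\varphi^*\cN_0$.

The image of $\cP$ in $\cM/J$ lies in $\Phi\cN'=\cN'$. Subtracting from a section of $\cP$ a section of $\cN$ with the same image gives an element of $J\cM_{\sigma'}$. This element is well defined modulo
$$u^{-j_{\sigma'}}\eps\cE_{\sigma'}\subset u^{-j-eh}\eps\varphi^*\cE_\sigma=u^{(p-1)j-eh}\cP_0\subset u^{e+1}\cP_0,$$
where the last inclusion uses $en<p-1$. We obtain a $\Lambda$-linear morphism $\rho:\cP\to J\cM_{\sigma'}/u^{e+1}\cP_0$ that restricts to the natural map on $\cP_0$. Among all such morphisms, choose one with image in $u^{-t}\cP_0/u^{e+1}\cP_0$ for the least possible $t\ge0$.

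By Lemma \ref{horizontal}, $u^t\rho$ reduces to a horizontal map $\rho_0:V(\cN_\sigma)\to V(\cN_0)\simeq\oV_\sigma$. If $t>0$, then $\rho_0$ kills $V(\cN_0)$. It therefore factors through an endomorphism of $\oV_\sigma$, which is a scalar $\lambda$. Subtracting from $\rho$ the composite $\cP\to\varphi^*\cE_\sigma\simeq\cP_0$ multiplied by $\lambda u^{-t}$ would then lower $t$.

Hence $t=0$, and $\rho_0$ is a retraction onto $V(\cN_0)$. By Lemma \ref{special fiber} it comes from a morphism $\cN_\sigma\to\cN_0/u$. The kernel is an extension of index $j-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lifting}]
Let $\cN$ have index $0$. Lifts of a local basis of $\cN'$ generate $\cN$ and form a basis of $\cM$, so $\cN$ is locally free over $\Lambda\otimes A_\alpha$. Fix $\sigma$ and put $V=V(\cN_\sigma)$, $V'=V(\cN'_\sigma)$. Say that a $\Lambda$-stable filtration of $V$ has \emph{defect} $s\ge0$ if, for $0\le i\le h$,
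$$\Fil^iV\text{ maps onto }\Fil^iV'\qquad\text{and}\qquad\Fil^iV\cap JV=\eps\Fil^{i-s}\oV_\sigma.$$
The preimages of the $\Fil^iV'$, for $i\le h$, give a filtration of defect $h$. Choose a filtration with minimal defect $s$.

Lift a local adapted basis of $V'$ to sections $x_l\in\Fil^{i_l}V$. The crystal
$$\cR=\Phi\cN_\sigma+E^{-s}\eps\Phi\cE_\sigma$$
is spanned by the $E^{-i_l}\tilde x_l$ and $E^{-s}\eps\Phi\cE_\sigma$. It is thus an extension of index $es$ in the component $\sigma'$. By Lemma \ref{unique}, $\cR=\gamma\cN_{\sigma'}+E^{-s}\eps\Phi\cE_\sigma$ for some $\gamma\in1+JB$.

Suppose $s>0$. Dividing by $\gamma\cN_{\sigma'}$ and reducing modulo $u$ gives a morphism $\cR\to(E^{-s}\eps\Phi\cE_\sigma)/u$ that is the natural map on $E^{-s}\eps\Phi\cE_\sigma$. Restrict it to $\Phi\cN_\sigma$ and apply Lemma \ref{rees} and the full faithfulness of $C^{-1}$. We get a $\Lambda$-linear map of Higgs sheaves $\rho:\gr V/p\to\gr\oV_\sigma$. For $x\in\Fil^{i-s}\oV_\sigma$, it takes the class of $\eps x$ in degree $i$ to the class of $x$ in degree $i-s$. The homogeneous part of $\rho$ of degree $-s$ has the same properties, and we replace $\rho$ by it. Put
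$$\Fil_{\mathrm{new}}^i=\ker(\Fil^iV\to\gr^iV\xrightarrow{\rho}\gr^{i-s}\oV_\sigma).$$
These subsheaves decrease with $i$, and $\Fil^0_{\mathrm{new}}=V$. They are Griffiths transverse because $\rho$ commutes with the Higgs fields. The formula for $\rho$ on $JV$ shows that they have defect $s-1$, a contradiction.

So $s=0$ in every component. Then the $x_l$ split the filtration, and $\Phi\cN=\gamma\cN$ for some $\gamma\in1+JB$. This gives the required model.
\end{proof}

\section{Geometrically irreducible local systems are Fontaine-Laffaille up to a twist}\label{comparison}

It remains to check that a model gives back the local system we started with.

\begin{pr}\label{compare}
Let $\Lambda$ be finite, and let $M$ be the Fontaine-Laffaille module attached to a model of $\bL$. Then $T(M)$ and $\bL$ are isomorphic as $\Lambda$-local systems on $X_{\oK}$.
\end{pr}

\begin{proof}
In $\Lambda\otimes W(C^\flat)$ we can write $c=b/\varphi(b)$. So replacing $\psi$ by $c\psi$ does not change the local system on $X_C$, and we may assume $\psi(\Phi\cN)=\cN$. Let $p^m\Lambda=0$ and $V=V(\cN)$.

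For a chart $\Spf R$, let $\overline R$ be the normalization of $R$ in a universal \'etale cover of $R[1/p]$. Put $A=A_{\inf}(\overline R)$, $\overline A=A/\fq$ and $N=\cN(A)$. Roots of the coordinates give a map from the chart to $A$. By Lemma \ref{constant}, $\varphi^*N/\fq=V\otimes_R\overline A$. Filter $\overline A$ by the ideals $E^i\overline A$ for $i\le n$. Since $\varphi(E)=p$ in $\overline A$, the divided Frobenius is $\varphi_i(E^ib)=\varphi(b)$. We will construct injections
\begin{equation}\label{injections}
D(M)\hookrightarrow\Hom_{\Fil,\varphi_i}(V,\overline A/p^m)\hookrightarrow\Hom_{A,\varphi}(N,A/p^m)\hookrightarrow\Hom(\bL,\bZ/p^m).
\end{equation}

The divided powers on $\overline A$ give a surjection $A_{\cris}(\overline R)\to\overline A$ compatible with $\Fil^i$ and $\varphi_i$ for $i\le n$. This defines the first map. The kernel $\mathfrak k$ of the surjection lies in $\Fil^n$, because $A_{\cris}/\Fil^n=A/E^n$. It is stable under $\varphi_n$, because $\overline A$ is $p$-torsion free. Hence $\varphi_i(\mathfrak k)\subset p\mathfrak k$ for $i\le h$. The sections $\varphi_i(x)$ generate $V$, so an element of $D(M)$ with values in $\mathfrak k$ has values in $p^j\mathfrak k$ for all $j$, and is zero.

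Let $g$ belong to the second group. The module $\varphi^*N$ is a summand of a sum of modules $A/p^j$ with $j\le m$. So $g$ lifts to an $A$-linear map $G:\varphi^*N\to A/p^m$. For $x\in\Fil^i$, the element $G(\tilde x)$ is divisible by $E^i$. Therefore $G'=G\circ\psi^{-1}$, defined after inverting $u$, takes $N$ to $A/p^m$. Put $\tau G=\varphi^*G'$. For $z=\psi(E^{-i}\tilde x)$, the element $1\otimes z$ is a lift of $\varphi_i(x)$, so modulo $\fq$ we have
$$(\tau G)(1\otimes z)=\varphi(E^{-i}G(\tilde x))\equiv\varphi_i(g(x))=g(\varphi_i(x))\equiv G(1\otimes z).$$
Thus $\tau G$ also lifts $g$.

Differences of lifts have the form $\fq G_1$ with $G_1\in\Hom_A(\varphi^*N,A/p^m)$, and
$$\tau(\fq G_1)=\varphi(uE)\,\varphi^*(E^hG_1\circ\psi^{-1}).$$
The semilinear operator $G_1\mapsto\fq^{-1}\tau(\fq G_1)$ is therefore divisible by $\varphi(E)$, and so topologically nilpotent. Hence $g$ has a unique lift with $\tau G=G$. This equation says that $G'$ commutes with Frobenius, and $g\mapsto G'$ is the second injection.

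Finally, $N[1/u]=\bL\otimes_{\bZ_p}A[1/u]$ and $(A[1/u]/p^m)^{\varphi=1}=\bZ/p^m$. Restriction to $\bL$ gives the third injection.

By Theorem \ref{faltings}, both ends of \eqref{injections} have order $|\Lambda|^n$. So all the maps are bijective. They match an element of $D(M)$ with the unique Frobenius-equivariant $G'$ such that $\varphi^*G'$ has the same reduction to $\overline A$. By the naturality in Lemma \ref{constant}, this description is independent of coordinates and their roots. It is also $\Lambda$-linear, equivariant for the geometric fundamental group of $R[1/p]$, and compatible with shrinking the chart. The local isomorphisms therefore glue over the analytic space $X_C$, and the result is algebraic because $X$ is proper.
\end{proof}

\begin{thm}\label{main}
Under the assumptions of Theorem \ref{intro main}, we have $\bL\otimes\chi\simeq T(M)|_{X_K}$ for a character $\chi$ of $G_K$ and a Fontaine-Laffaille module $M$ with weights in $[0,n-1]$. Over $\overline k$, each component of $M\otimes_\Lambda\bF$ is a stable bundle with connection and has $\gr^0\ne0$.
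\end{thm}

\begin{proof}
Write $\Lambda=\varprojlim\Lambda_r$, where $\Lambda_0=\bF$ and each transition map has kernel of length at most one. Theorem \ref{residual} and Proposition \ref{lifting} give compatible models of the $\bL_r=\bL\otimes\Lambda_r$, and hence compatible Fontaine-Laffaille modules $M_r$.

By Burnside's theorem and Nakayama's lemma, the geometric monodromy of $\bL_r$ spans the matrix algebra. So $\End_{X_{\oK}}(\bL_r)=\Lambda_r$. By Proposition \ref{compare}, the module $\chi_r=\Hom_{X_{\oK}}(\bL_r,T(M_r))$ of $\Lambda_r$-linear maps is free of rank one. It carries an action of $G_K$, and evaluation $\bL_r\otimes\chi_r\to T(M_r)|_{X_K}$ is an isomorphism. These isomorphisms are compatible as $r$ varies, and we pass to the limit.
\end{proof}

\section{Fields of moduli and reduction of Galois covers}

In this section $k$ is algebraically closed.

\begin{thm}\label{gap}
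Let $\rho:\pi_1(X_{\oK})\to GL_n(\Lambda)$ be continuous with absolutely irreducible reduction. Suppose that its isomorphism class has a $G_{K_0}$-orbit of size $e<(p-1)/n$. Then $e=1$ and $\rho\simeq T(M)|_{X_{\oK}}$ for a Fontaine-Laffaille module $M$.
\end{thm}

\begin{proof}
Let $G_K$ be the stabilizer, so that $K/K_0$ is totally ramified of degree $e$. A point of $X(W)$ gives an action of $G_K$ on $\pi_1(X_{\oK})$. The pairs $(g,Q)\in G_K\times GL_n(\Lambda)$ with $Q\rho Q^{-1}=\rho\circ g$ form a profinite extension of $G_K$ by $\Lambda^\times$. It splits, since $G_K$ has cohomological dimension at most one. So $\rho$ descends to $X_K$, and Theorem \ref{main} applies. As $T(M)$ is defined over $K_0$, we get $e=1$.
\end{proof}

\begin{cor}\label{branched}
Let $X$ be a curve and let $Z\subset X$ be a divisor \'etale over $W$. Let $\rho:\pi_1((X\setminus Z)_{\oK})\to GL_n(\Lambda)$ have absolutely irreducible reduction and local monodromies of finite order prime to $p$. Then its $G_{K_0}$-orbit has either one element or at least $(p-1)/n$ elements.
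\end{cor}

\begin{proof}
Let $N$ be prime to $p$ and divisible by the local orders. Choose a nonempty \'etale divisor $Z'$ disjoint from $Z$ with $N\mid\deg(Z+Z')$. An $N$-th root of $\cO(Z+Z')$ defines a cyclic cover $f:X'\to X$, smooth and projective over $W$, and totally ramified along $Z+Z'$. By Abhyankar's lemma, $f^*\rho$ extends to $X'_{\oK}$. Total ramification along $Z'$ makes the geometric fundamental group of $X'\setminus f^{-1}Z$ surject onto that of $X\setminus Z$. So $f^*\rho$ has absolutely irreducible reduction and the same Galois stabilizer as $\rho$. Now apply Theorem \ref{gap}.
\end{proof}

Corollary \ref{intro belyi} follows, because the ramification indices above $p$ in a field of moduli are the sizes of the orbits of inertia groups.

\begin{cor}\label{good}
Let $\bL$ be as in Theorem \ref{intro main}. Suppose that $G_K$ acts by scalars on the stalk of $\bL\otimes\bF$ at one point $x\in X(W)$. Then the geometric monodromy of $\bL$ factors through $\pi_1(X_k)$. In other words, the finite covers that it defines have good reduction.
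\end{cor}

\begin{proof}
Take $M$ from Theorem \ref{main}. After enlarging $\bF$ to a field of order $p^f$, the representation $T(M_x\otimes\bF)$ of $G_{K_0}$ is an iterated extension of characters. By \cite[Th\'eor\`eme 5.3]{fl}, these have the form $\omega^{\sum a_ip^i}$, where $\omega$ or its inverse is a fundamental character of level $f$. For fixed $i$, the exponents $a_i\in[0,n-1]$ run through the weights of the $i$-th component.

Any two of these characters agree on $G_K$, so $p^f-1$ divides $\sum e(a_i-a'_i)p^i$. Since $|e(a_i-a'_i)|<p-1$, we get $a_i=a'_i$ for all $i$. Each component therefore has a single weight, which must be $0$. Thus the filtration of $M$ is trivial. So $M$ is a unit-root crystal, and $T(M)$ extends to an \'etale local system on $X$.
\end{proof}

\begin{example}\label{sharp}
Let $p>2$ and let $X$ be the canonical lift of an ordinary elliptic curve, so that $X[p]\simeq\mu_p\times\bZ/p$. The projection to $\mu_p(\oK)\simeq1+p\bZ/p^2$ defines a character $\pi_1(X_{\oK})\to(\bZ/p^2)^\times$. Its orbit has exactly $p-1$ elements. It descends to $K_0(\zeta_p)$ but not to $K_0$. So Theorems \ref{intro main} and \ref{intro gap} both fail for $n=1$ and $en=p-1$.
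\end{example}

\end{document}
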